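# Recurrence of the planar random walk in a weakly disordered Dirichlet environment

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the random walk on $\mathbb Z^2$ whose transition probabilities are i.i.d. Dirichlet$(\alpha,\alpha,\alpha,\alpha)$ vectors is almost surely recurrent for all sufficiently large $\alpha$. Equivalently, weakly reinforced directed-edge reinforced random walk on $\mathbb Z^2$ is recurrent.

## 1. The result

Put independent Gamma$(\alpha,1)$ variables $W_{xy}$ on the directed nearest-neighbour edges of $\mathbb Z^2$. Let $W_x=\sum_yW_{xy}$ and $\omega(x,y)=W_{xy}/W_x$. We write $\mathbb P,\mathbb E$ for the environment, and $P_x,E_x$ for the Markov chain with kernel $\omega$.

**Theorem.** *There is $\alpha_0<\infty$ such that, for every $\alpha\ge\alpha_0$, this chain is recurrent for $\mathbb P$-almost every environment.*

The averaged walk chooses each directed edge with probability proportional to $\alpha$ plus the number of its previous traversals [ST]. That walk is therefore recurrent too.

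**Previous results.** Gantert, Kochler and Pène [GKP] proved recurrence of certain non-reversible planar walks whose environment depends on one coordinate. Brémont [B] gave a recurrence criterion for a large class of such stratified media. Bou-Rabee and Peres [BP] recently proved transience of the randomly oriented Manhattan lattice.

For environments that are i.i.d. over sites, planar recurrence is known in the balanced case, where every local drift vanishes [Z]. The weak-disorder theory of [BK, BZ] requires $d\ge3$.

Dirichlet walks are transient for $d\ge3$ [S], and for $d=2$ when the mean drift is nonzero [ST]. The survey [ST] singles out recurrence in the symmetric planar case as open. Perrel and Sabot [PS] derive consequences of this conjecture.

**What is new.** The theorem proves the conjecture for large equal weights. To my knowledge, it gives the first recurrent i.i.d. elliptic nearest-neighbour environment on $\mathbb Z^2$ that is not balanced. Small weights and unequal horizontal and vertical weights are not covered, and $\alpha_0$ is not computed.

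**Method.** We show that at a positive proportion of scales $2^k$, the walk returns to the origin with probability at least $c/k$. Sections 3–5 bound a flux across a box of side $2^k$ by $Ck$. Section 6 gives enough regularity to turn this into the return estimate.

Several ideas are borrowed. The area formula is a discrete form of Dykhne duality, expressed through Maxwell's reciprocal figures. Lemma 1 uses Sabot's flow method [S]. The one-site identity (4.2) is related to the identity in [PS]. The independence of paths until they meet is used as in Zerner and Merkl [ZM]. The subadditive quantity of Section 6 is adapted from Armstrong, Kuusi and Mourrat [AKM].

Throughout, $\alpha$ is large, $L$ is a power of two, and $\ell=\log L$. Constants in $\lesssim$ may depend on $\alpha$ but not on the scale. In Section 3 and Lemmas 10 and 11 they are absolute.

## 2. Excursions

Fix a rectangle with lattice corners. Let $V$ be its interior sites. Its *terminals* are its boundary sites other than the corners. We keep only edges with an endpoint in $V$.

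Let $G(x,y)$ be the Green function of the walk with jump rates $W$, killed at the terminals. It vanishes if $x$ or $y$ is a terminal. Under the *excursion measure* $\mu$, a path steps from a terminal $b$ to its neighbour $x$ with weight $W_{bx}$, and then follows $P_x$ until it hits a terminal.

Let $t_x$ be the time spent at $x\in V$, and put $\pi_x=\mu(t_x)$. At terminals put $t_b=0$ and $\pi_b=1$. Define
$$z_{xy}=\pi_xW_{xy},\qquad \Lambda_{ab}=\mu(\text{start at }a,\text{ end at }b),\qquad \partial_e=W_e\frac{\partial}{\partial W_e}.$$

For $e=(x,y)$ let $S_e$ be the number of traversals of $e$ minus $W_et_x$. These compensated counts are orthogonal in $L^2(\mu)$, and for path functionals $F$,
$$\mu(S_e^2)=z_e,\qquad \partial_e\mu(F)=\mu(FS_e).\tag{2.1}$$

A *form* is an antisymmetric function $\xi$ on edges, and $\xi(\gamma)$ is its sum along a path $\gamma$. It is *harmonic* if $\sum_yW_{xy}\xi_{xy}=0$ on $V$. In that case $\xi(\gamma)=\sum\xi_eS_e$. Hence, for harmonic forms,
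$$\mu\big(\xi(\gamma)\xi'(\gamma)\big)=\sum_ez_e\xi_e\xi'_e.\tag{2.2}$$

The time-reversal lemma [S, ST] says that on a finite graph with divergence-free weights, the reversal of a Dirichlet environment is Dirichlet with the reversed weights. Apply it with all terminals identified. Since the row sums are independent of the transition probabilities, we get:

**(R)** The rates $\check W_{yx}=z_{xy}/\pi_y$ have the same joint law as $W$. Their excursion measure is the image of $\mu$ under path reversal.

**Lemma 1.** *Let $\eta>0$ and $\alpha\ge\alpha(\eta)$. In a square of side $L$, let $K$ be the maximum of all $\pi_x$, $\pi_x^{-1}$ and $W_e^{-1}$. Then $\mathbb E[K^2;K>L^\eta]\lesssim L^{-10}$. For every deterministic set $\mathcal E$ of excursions,*
$$\operatorname{Var}\mu(\mathcal E)\lesssim L^\eta\,\mathbb E\mu(\mathcal E)+1.\tag{2.3}$$

*Proof.* Take a unit flow $0\le\theta\le1$ from $x$ to the terminals with $\sum\theta_e^2\le C\ell$. Then $\pi_x=\prod_{(p,q)}(\check W_{qp}/W_{pq})^{\theta_{pq}}$. By Cauchy–Schwarz and (R), for $|s|\le\alpha/4$,
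$$\mathbb E\pi_x^s\le\prod_e\frac{\sqrt{\Gamma(\alpha+2s\theta_e)\Gamma(\alpha-2s\theta_e)}}{\Gamma(\alpha)}\le L^{Cs^2/\alpha}.$$
So for any fixed $s>0$ we have $\mathbb EK^s\lesssim L^3$ once $\alpha$ is large. This gives the first claim.

The Gamma Poincaré inequality is $\operatorname{Var}F\le\mathbb E\sum_eW_e^{-1}(\partial_eF)^2$. We have $W_e^{-1}\le K/z_e$. By (2.1) and Bessel's inequality, $\sum_e(\partial_e\mu(\mathcal E))^2/z_e\le\mu(\mathcal E)$. Thus the variance is at most $\mathbb E[K\mu(\mathcal E)]$. The total mass of $\mu$ has second moment $O(L^2)$, so (2.3) follows. ∎

## 3. Deterministic estimates

Work in a square of side $L$ with arbitrary positive rates. Project the terminals radially onto the unit circle, and extend this map harmonically to a map $h$ on $V$.

Tutte's theorem, in the form allowing nonsymmetric weights [GGT], states the following. If the outer cycle of a 3-connected planar graph is drawn as a convex polygon, and every other vertex is a strictly convex combination of its neighbours, then the drawing is an embedding with strictly convex faces. It applies here after consecutive terminals are joined.

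In Sections 3 and 4 we identify $x$ with $h(x)$. The edges cut the open unit disc $\mathbb D$ into faces $f$, with areas $|f|$. Each face is a triangle or quadrilateral, together with a circular segment if it is a *boundary face*. We write $\|\cdot\|$ for the Lebesgue $L^2$ norm and $u\wedge v=\det(u,v)$.

Define
$$\Sigma=\sum_{a,b}\Lambda_{ab}|a-b|^{7/4},\qquad \mathcal X=\sum\Lambda_{ba}\Lambda_{dc}.$$
The second sum is over quadruples such that the chords $[b,a]$ and $[d,c]$ meet, and each of $a,c$ is at distance at least $10^{-4}$ from the other three points. We allow $b=d$.

### 3.1 An area formula

Let $U$ be bounded, open and convex. A *balanced flow* is a finite family of directed segments $e=[p,q]$, with interiors in $U$ and real weights $z_e$. At each $v\in U$ we require that inflow equals outflow, and that $\sum_{e=[v,q]}z_e(q-v)=0$.

These conditions give piecewise constant functions $\psi$ (scalar) and $k$ (vector), unique up to constants, which increase by $z_e$ and $z_eq$ when $e$ is crossed from right to left. Put $F(w)=k(w)-\psi(w)w$. Its jump across $e$ is $z_e(q-w)$, which is parallel to $e$.

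For $v\in\overline U$, list the jumps $J_1,\dots,J_n$ of $F$ at $v$ in counterclockwise order. Each is $z_e|q-v|$ times the unit vector from $v$ along the corresponding ray. Put $A_v=\frac12\sum_{i<j}J_i\wedge J_j$. If the weights at $v$ have a common sign, this is the area of a convex polygon, so $A_v\ge0$. Filling in jumps with straight segments, we have
$$\tfrac12\oint_{\partial U}F\wedge dF=\|\psi\|^2+\sum_vA_v.\tag{3.1}$$

To see this, note that $F$ maps each cell of the arrangement by a homothety of ratio $-\psi$. Sum Green's formula over the cells. The two images of an interior edge, together with the jumps at its ends, lie on one line and enclose no area. The remaining jump segments give the terms $A_v$.

The flow $z$ of Section 2 is balanced in $\mathbb D$. It has $A_x=\pi_x^2\sigma_x$ for $x\in V$, where $\sigma_x$ is the area of the polygon with sides $W_{xy}(y-x)$. It has $A_b=0$ at terminals. Since $\sigma_x$ is at most $W_x^2$ times the area of the faces at $x$,
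$$\textstyle\sum_x\sigma_x\lesssim\max_xW_x^2.\tag{3.2}$$

**Lemma 2.** *For the flow $z$, and any choice of the constant in $\psi$, we have $\mathcal X\lesssim\|\psi\|^2+\sum_x\pi_x^2\sigma_x$.*

*Proof.* Consider the flow of chords $[b,a]$ with weights $\Lambda_{ba}$. At each terminal it has the same net flux as $z$. It also has the same jump of $F$, because $\sum_a\Lambda_{ba}(a-b)=W_{bx}(x-b)$. After matching constants, the left sides of (3.1) agree.

For the chord flow, $\sum A_v$ is at least the sum, over pairs of chords meeting at a point $P$, of $\frac12\Lambda_{ba}\Lambda_{dc}|(a-P)\wedge(c-P)|$. Finally,
$$|(a-P)\wedge(c-P)|\ge\operatorname{dist}(a,\text{line }dc)\operatorname{dist}(c,\text{line }ba)=\tfrac14|a-d||a-c|^2|c-b|.\qquad∎$$

### 3.2 Mean winding fields

Interpolate the walk by a continuous martingale $X$. From a vertex $p$, run Walsh Brownian motion on the segments $[p,q]$, with weights proportional to $W_{pq}|q-p|$, until a neighbour is reached. Then repeat. The state of $X$ includes the current centre $p$.

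Let $U\subset\mathbb D$ be open and convex, of diameter at most $\rho$. Fix a generic point $g\in\partial U$. For a vertex $x\in U$, form a loop from the segment $[g,x]$, the path of $X$ until it exits $U$, and the counterclockwise boundary arc back to $g$. Let $\Theta_x^U(w)$ be its expected winding number about $w$. We also allow $x\in\partial U$, with a trivial path.

Let $\psi_{xy}$ be $\Theta_y^U-\Theta_x^U$ plus the winding number of the triangle $g\to x\to y\to g$. For a function $\psi$ with boundary values, define the quadratic form
$$\mathcal B(\psi)=\tfrac12\int F_0\wedge dF_0,\qquad F_0(s)=-\int_g^s\psi\,dw,$$
where the integrals run counterclockwise along $\partial U$, starting from $g$.

**Lemma 3.** *We have $\|\Theta_x^U\|\lesssim\rho$ and*
$$\|\Theta_y^U-\Theta_x^U\|^2\lesssim\rho|x-y|+\rho\int_{\partial U}|\Theta_y^U-\Theta_x^U|\,ds.\tag{3.3}$$

*Proof.* Let $v=y-x$, and choose $o\in\partial U$ with $x\in[o,y]$. Cut the edges at $\partial U$. Take the expected edge flow of the walk from $y$, minus that of the walk from $x$. Add $[o,y]$ with weight $1$ and $[o,x]$ with weight $-1$. This flow is balanced. Normalising $\psi=k=0$ near $g$ gives $\psi=\psi_{xy}$.

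Along $\partial U$, the field $F$ follows $F_0$ apart from a jump $-v$ at $o$. So the left side of (3.1) is $\mathcal B(\psi)+v\wedge F(o)$.

At a vertex $p$, the jumps due to the two walks are a common multiple of the vectors $W_{pq}(q-p)$. They therefore contribute a nonnegative area, whatever the sign of that multiple.

At $p\in(o,y]$, the added segments contribute a further term $J(p)\wedge S_p$. Here $S_p$ is the sum of the jumps on rays to the left of $[o,y]$, while $J(p)=v$ on $(o,x]$ and $J(p)=y-p$ on $[x,y]$. Hence
$$\|\psi_{xy}\|^2\le\mathcal B(\psi_{xy})+v\wedge F(o)-\sum_{p\in(o,y]}J(p)\wedge S_p.\tag{3.4}$$

On $\partial U$ we have $|\psi|\le1$. So $|F(o)|\lesssim\rho$ and $|\mathcal B(\psi)|\lesssim\rho\int_{\partial U}|\psi|$.

For either walk separately, the components of the $S_p$ normal to $v$ are nonnegative. By Dynkin's formula, their sum is the expected positive part of the height of the exit point above the line $oy$. This is at most $\rho$, so the last sum in (3.4) is $O(\rho|v|)$. This proves (3.3). Taking $x\in\partial U$ gives the bound on $\|\Theta_y^U\|$. ∎

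If $[x,y]$ is an edge, the sum in (3.4) telescopes. With $F$ evaluated on that edge, we obtain
$$v\wedge F\ge\|\psi_{xy}\|^2-\mathcal B(\psi_{xy}).\tag{3.5}$$

### 3.3 The winding field of an excursion

Let $\operatorname{ind}_\gamma(w)$ be the winding number about $w$ of a path $\gamma$ closed by its chord.

**Lemma 4.** $\mu\big(\|\operatorname{ind}_\gamma\|^2\big)\lesssim\ell\,\Sigma$.

*Proof.* We first show that for $X$ started in any state, and stopped on leaving a convex $U\subset\mathbb D$ of diameter at most $s$,
$$E\|\operatorname{ind}\|^2\lesssim\ell s^2.\tag{3.6}$$

*Pieces.* Put $\rho_j=2^{-j}s$. The whole path is the piece of level $0$, with domain $U$. Split each piece of level $j-1$ into consecutive children of level $j$. Each child runs until it leaves its domain. That domain is the parent's domain intersected with the ball of radius $2\rho_j$ about the point of $\rho_j\mathbb Z^2$ nearest to the child's start. A child other than the last is called *full*. It has displacement at least $\rho_j$.

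Conditionally on the past at the start of a level-$j$ piece $I$, the following hold.

(a) The expected number of level-$(j+d)$ pieces in $I$ is $O(4^d)$. The number $n_I$ of children has uniformly exponential tails.

(b) The number of level-$(j+d)$ pieces in $I$ whose domain contains a given point has $L^p$ norm $O(p(d+1)2^d)$.

For (a), orthogonality of martingale increments bounds the expected number of full pieces of level $j+i$ by $C4^i$. Every subpiece except the first starts at the end of a full piece.

For (b), the quadratic variation accumulated during $I$ in a ball of radius $C\rho_{j+d}$ has mean $O(\rho_j\rho_{j+d})$. This follows from Itô's formula for a convex function that is quadratic on the ball and has gradient $O(\rho_{j+d})$. Among any $d+2$ consecutive starting times, two end full pieces of the same level, so $X$ oscillates by at least $\rho_{j+d}$ between them. This bounds the mean count by $C(d+1)2^d$.

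In both cases the bound on the mean also holds for the remaining count at later stopping times. Iterating Markov's inequality gives the stated tails and moments.

*Martingale decomposition.* Let $m_I$ be the expectation of $\operatorname{ind}_I$ given the past at the start of $I$. Let $\Pi_I$ be the polygon through the endpoints of its children. Put
$$Y_I=\operatorname{ind}_{\Pi_I}+\sum_{I'\text{ child of }I}m_{I'}-m_I,\qquad M_j=\sum_{I\text{ of level }j}Y_I.$$
The $Y_I$ of a given level are martingale differences, with $\|Y_I\|\lesssim n_I\rho_j$.

Call $I$ *active* if its domain contains a vertex. Otherwise the motion is along one segment and $Y_I=0$. Let $u_j$ be $\rho_j^2$ times the expected number of active pieces of level $j$. By (a) and (b),
$$E\|M_j\|^2\lesssim u_j\lesssim s^2\min\{1,L^2(j+1)2^{-j}\},\qquad\text{so}\qquad\sum_ju_j\lesssim\ell s^2.$$

*Cross terms.* Fix a piece $I$ of level $j$, and let $Z_I$ be the sum of $Y_{I'}$ over its subpieces of level $j+d$. Then $E\langle M_j,M_{j+d}\rangle=E\sum_I\langle Y_I,Z_I\rangle$. Condition on the past at the start of $I$. By (a), $E\|Z_I\|^2\lesssim\rho_j^2$.

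For a fixed $\varphi\in L^2$, the quantity $|\langle Y_{I'},\varphi\rangle|$ is at most $Cn_{I'}\rho_{j+d}$ times the norm of $\varphi$ on the domain of $I'$. The Burkholder–Rosenthal inequality and (b) give, for $p\ge2$,
$$\big(E|\langle Z_I,\varphi\rangle|^p\big)^{1/p}\lesssim p^3\,2^{-d/3}\rho_j\|\varphi\|.\tag{3.7}$$

Let $\mathcal F$ consist of the indicators of convex subsets of the domain of $I$, together with all $\Theta_x^{U'}$. Here $U'$ is the domain of $I$ or one of the $O(1)$ possible domains of its children. Conditioning on the first vertex reached expresses each $m$ as a mixture of fields $\Theta$, plus boundedly many averaged signed triangles and caps. So $Y_I$ lies in $Cn_I$ times the absolutely convex hull of $\mathcal F$.

The family $\mathcal F$ has an $\varepsilon\rho_j$-net in $L^2$ of size $\exp(C\varepsilon^{-4})$. For convex sets, use a grid. For the fields $\Theta$, use (3.3) and the fact that their boundary values are monotone functions with values in $[0,1]$. Applying (3.7) on the net with $p=\varepsilon^{-4}$ gives
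$$\Big(E\sup_{\varphi\in\mathcal F}\langle Z_I,\varphi\rangle^2\Big)^{1/2}\lesssim\rho_j^2\big(\varepsilon+\varepsilon^{-12}2^{-d/3}\big).$$
Take $\varepsilon=2^{-d/39}$. Then $|E\langle M_j,M_{j+d}\rangle|\lesssim2^{-d/39}u_j$.

It follows that $m_{\rm root}+\sum_{j<n}M_j$ has mean square norm $O(\ell s^2)$, uniformly in $n$. This sum equals $\operatorname{ind}$ outside the $4\rho_n$-neighbourhood of the edges. Fatou's lemma proves (3.6).

*Excursions.* After the first step of an excursion from $b$, cut it at its exits from the balls $B(b,2^{-i})$, $i\ge-2$. Close each portion through $b$. Portion $i$ is present only if $\sup|X-b|\ge2^{-i-1}$. Cauchy–Schwarz with weights $2^{i/4}$ and (3.6) give
$$\mu\|\operatorname{ind}_\gamma\|^2\lesssim\ell\sum_i2^{-7i/4}\,\mu\big(\sup|X-b|\ge2^{-i-1}\big)\lesssim\ell\,\Sigma.$$
The last step is Doob's $L^{7/4}$ inequality. ∎

### 3.4 Winding of the loop erasure

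**Lemma 5.** *Suppose $B(w,r)$, with $r\le\frac12$, lies in the polygon of a face with vertex $x$. Let $\theta$ be the winding about $w$, measured in turns, of the loop-erased walk from $x$ to the terminals. Then $E_xe^{c|\theta|}\le r^{-C}$.*

*Proof.* For $A\subset V$ write $\Delta(A)=\det(I-\omega)|_A$. The loop erasure equals a simple path $\lambda$ with probability $\omega(\lambda)\Delta(V\setminus\lambda)/\Delta(V)$. The same is true of the branch from $x$ to the final terminal in the tree of first-entrance edges: decompose at the first visits to the vertices of $\lambda$. We take $\lambda$ to be this branch. Extend both $\lambda$ and $X$ by the initial segment $[w,x]$ and by a final outward radial ray.

Fix $\rho=2^jr\le8$. Let $O_j$ be the maximal number of disjoint time intervals with displacement at least $\rho$ before $X$ leaves $B(w,2\rho)$. Let $\beta$ be the branch of the tree to the exit point from this ball, including its last partial edge. The points of $\beta$ are visited in order by $X$ before the exit. The arcs $\beta$ and $\lambda$ agree initially and are then disjoint.

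We claim that the continuous argument of $\beta-w$ has range $O(1+O_j)$ over the points of radius at least $\rho$. Let $p$ be the first point of $\beta$ at radius $\rho$. Each later excursion into $B(w,\rho)$ avoids the initial arc from $w$ to $p$. It is therefore homotopic, in the punctured disc, to a circular arc avoiding $p$. So a range of $n$ turns forces visits, on $n-O(1)$ different sheets, to the ray from $w$ through $p$ at radius at least $\rho$. Between such visits $\beta$ meets the opposite ray. This proves the claim.

Lift to the universal cover of the punctured disc. Until it reaches radius $2\rho$, the arc $\lambda$ stays between the translates of $\beta$ by $\pm1$ turn. Its winding between its first visits to radii $\rho$ and $2\rho$ is therefore $O(1+O_j)$. Hence $|\theta|\lesssim\sum_j(1+O_j)$, a sum of $O(\log(1/r))$ terms.

All but one of the intervals counted by $O_j$ lie between the exits from $B(w,\rho/2)$ and $B(w,2\rho)$. As in (a), their number has exponential tails conditionally on the past. These time windows are disjoint for indices $j$ of the same parity. The lemma follows. ∎

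## 4. The crossing inequality

**Proposition 6.** *In a square of side $L$, we have $\mathbb E\mathcal X\lesssim\ell\,\mathbb E\Sigma+\ell^2$.*

*Proof.* **Step 1: integration by parts.** Fix a deterministic form $\zeta$ and numbers $(c_p)_{p\in V}$. Define $\xi_{pq}=\zeta_{pq}+\phi(q)-\phi(p)$, where $\phi$ vanishes at the terminals and is chosen so that $\sum_qW_{pq}\xi_{pq}=-c_p$ on $V$. Let $D=\sum_e\xi_e\partial_e$.

For $e=(p,q)$ we have $\partial_e\phi(v)=G(v,p)W_e\xi_e$. The flow $W_{pq}G(q,p)$ is divergence-free, since its inflow and outflow at $p$ both equal $W_pG(p,p)-1$. Put $H(\zeta)=\sum W_{pq}G(q,p)\zeta_{pq}$. Then
$$\sum_e\partial_e\xi_e=H(\zeta)+\sum_pc_pG(p,p),\qquad \sum_eW_e\xi_e=\mu(\zeta)+\sum_pc_p(\pi_p-1).$$
Now use $\mathbb E\,\partial_e\Phi=\mathbb E[(W_e-\alpha)\Phi]$ with $\Phi=\xi_eF$. The terms in $\alpha$ cancel by antisymmetry, leaving
$$\mathbb E[DF]=\mathbb E\Big[F\Big(\mu(\zeta)-H(\zeta)+\sum_pc_p\big(\pi_p-1-G(p,p)\big)\Big)\Big].\tag{4.1}$$

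All quantities used below are bounded by polynomials of bounded degree in $W$ and $G$. They are integrable for large $\alpha$, because $G(x,y)\le G(y,y)\le(W_y\,\omega(\lambda))^{-1}$ for any simple path $\lambda$ from $y$ to a terminal.

**Step 2: vertices.** Take $\zeta=0$ and $c=\mathbf 1_x$. Abbreviate $\pi=\pi_x$, $G=G(x,x)$ and $\sigma=\sigma_x$. Then
$$\mathbb E[DF]=\mathbb E[(\pi-1-G)F].\tag{4.2}$$
Here $\phi=G(\cdot,x)$. To first order in $t$, the deformation changes the generator $\mathcal L$ to $e^{-t\phi}\mathcal Le^{t\phi}+t\mathbf 1_x$. Therefore
$$DG=G^2,\qquad D\pi=2G\pi,\qquad Dh(y)=G(y,x)\big(h(x)-h(y)\big).$$
Each vector $W_{xy}(y-x)$ thus has derivative $-G$ times itself, so $D\sigma=-2G\sigma$.

The choice $F=(1+\pi+G)\sigma$ in (4.2) gives $\mathbb E[\pi^2\sigma]=\mathbb E\sigma$. The choice $F=\pi\sigma$ gives $\mathbb E[\pi G\sigma]\le\mathbb E[\pi^2\sigma]$. By (3.2),
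$$\mathbb E\sum_x\big(\pi_x^2+\pi_xG(x,x)\big)\sigma_x\lesssim\ell^2.\tag{4.3}$$

**Step 3: faces.** For a face $f$ and a boundary face $g$, let $\zeta^{fg}$ count signed crossings of a fixed dual path from $g$ to $f$. Choose the sign so that its sum along a loop is the winding number about $f$. Take $c=0$, and call the resulting form and derivative $\xi^{fg}$ and $D_{fg}$. The number $H_f=H(\zeta^{fg})$ does not depend on $g$, and it vanishes for boundary faces $f$.

Let $\zeta^f$ and $D_f$ be the averages over $g$. Then $\psi_f=\mu(\zeta^f)$ is a choice of $\psi$ in Lemma 2. By (2.1), $D_f\psi_f=\mu(\zeta^f(\gamma)^2)$. Apply (4.1) to $F=\psi_f|f|$ and sum over $f$:
$$\mathbb E\|\psi\|^2=\mathbb E\big[T_1+\tfrac12T_2+\tfrac12T_3\big],\tag{4.4}$$
where
$$T_1=\sum_f|f|\,\mu\big(\zeta^f(\gamma)^2\big),\qquad T_2=\sum_f\psi_fD_f|f|,\qquad T_3=\sum_f\psi_f\big(D_f|f|+2H_f|f|\big).$$

*The term $T_1$.* Let $\gamma$ run from $a$ to $b$. As a function on the disc, $\zeta^{\cdot}(\gamma)$ equals $\operatorname{ind}_\gamma\pm(\mathbf 1_C-\vartheta)$. Here $C$ is the smaller cap cut off by $[a,b]$, and $\vartheta\lesssim|a-b|$ is the fraction of boundary faces along its arc. Lemma 4 gives $T_1\lesssim\ell\Sigma$.

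*The term $T_2$.* It suffices to treat each $g$ separately. With $X_\tau$ the exit point, a vertex $x$ moves under $D_{fg}$ with velocity
$$R_f(x)=\operatorname{Cov}_x\big(\zeta^{fg}(\gamma),X_\tau\big).$$
If $f$ and $f'$ lie to the left and right of $(x,y)$, the martingale property gives
$$R_f(x)-R_{f'}(x)=G(x,x)W_{xy}(y-x).$$
So $r_{xy}=R_f(x)\wedge(y-x)$ is the same for both faces. As $f$ goes around $x$, the points $R_f(x)$ trace a polygon of area $G(x,x)^2\sigma_x$. Hence $\sum_yz_{xy}r_{xy}=2\pi_xG(x,x)\sigma_x$.

The derivative $D_{fg}|f|$ is the sum of $\frac12(r_{xy}-r_{yx})$ over the counterclockwise edges of $f$. Summation by parts gives
$$\sum_f\psi_fD_{fg}|f|=\tfrac12\sum_{(x,y)}z_{xy}(r_{xy}-r_{yx})=2\sum_x\pi_xG(x,x)\sigma_x-\tfrac12\sum_{(x,y)}z_{xy}(r_{xy}+r_{yx}).$$

Apply (3.5) in $\mathbb D$, with its reference point on the arc of $g$. The field $\psi_{xy}$ equals $\xi^{fg}_{xy}$ on each face $f$. Summing jumps along the dual path shows that, on the edge $[x,y]$, the field $F$ of (3.5) equals $R_f(y)-R_f(x)$ modulo multiples of $y-x$. Thus
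$$r_{xy}+r_{yx}\ge\|\xi_{xy}^{\cdot g}\|^2-\mathcal B(\xi_{xy}^{\cdot g}).$$
By (2.2), the $z$-weighted sum of the right side is $\mu\big[\|\zeta^{\cdot g}(\gamma)\|^2-\mathcal B(\zeta^{\cdot g}(\gamma))\big]$.

Now $\zeta^{\cdot g}(\gamma)=\operatorname{ind}_\gamma\pm\mathbf 1_C$, where $C$ is the cap whose arc avoids $g$. Directly from the definition, $\mathcal B(\zeta^{\cdot g}(\gamma))=|C|$. The integrand is therefore $\|\operatorname{ind}_\gamma\|^2\pm2\langle\operatorname{ind}_\gamma,\mathbf 1_C\rangle$. This is at least minus the area of the convex hull of $\gamma$. By Doob's inequality,
$$T_2\le2\sum_x\pi_xG(x,x)\sigma_x+O(\Sigma).$$

*The term $T_3$.* Split the polygon of $f$ into at most two triangles. Circular segments contribute nothing. Fix $g$ and a triangle $T$ with counterclockwise vertices $x_1,x_2,x_3$, and write $\zeta=\zeta^{fg}$.

Replace $\omega$ by $\omega e^{t\zeta}$. Let $K_t(x,b)$ be the resulting total weight of paths from $x$ to $b$, and let $\Delta_t$ be the resulting determinant. Then $(\log\Delta_t(V))'=-H_f$ at $t=0$. The points
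$$h_t(x)=\sum_bK_t(x,b)\,b\Big/\sum_bK_t(x,b)$$
have velocity $R_f(x)$ at $t=0$.

Fomin's identity [F] expands $\det[K_t(x_i,b_j)]$ as a sum over disjoint simple paths $\lambda=(\lambda_i)$ from the $x_i$ to the $b_j$. The terms are
$$\pm\,\omega(\lambda)e^{t\zeta(\lambda)}\Delta_t(V\setminus\lambda)/\Delta_t(V),$$
with the sign of the matching. No cycle avoiding $\lambda$ surrounds $f$, so $\Delta_t(V\setminus\lambda)$ does not depend on $t$. By planarity, three disjoint paths end in counterclockwise order.

Apply Cauchy–Binet to $\det[(1,h_t(x_i))]$, and use this expansion for three paths and for one path. The area of the deformed triangle is
$$|T|_t=\Big(\frac{\Delta_t(V)}{\Delta_0(V)}\Big)^2\;\frac{E\big[\mathsf A\,e^{t\sum_i\zeta(\lambda_i)}\big]}{\prod_iE\,e^{t\zeta(\lambda_i)}}.$$
Here the $\lambda_i$ are the branches from the $x_i$ in the forest generated by Wilson's algorithm. The variable $\mathsf A$ is the area of the triangle formed by their endpoints, which vanishes unless they are disjoint. In particular $E\mathsf A=|T|$.

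Let $E^*$ be the law biased by $\mathsf A$. Its density is at most $4/|T|$. Differentiating,
$$D_{fg}|T|+2H_f|T|=|T|\sum_i\big(E^*\zeta(\lambda_i)-E\zeta(\lambda_i)\big).$$
Up to a constant and a bounded error, $\zeta(\lambda_i)$ is the winding of a loop-erased walk about the incentre of $T$. The inradius is at least $|T|/3$. Lemma 5 and Jensen's inequality bound the right side, in absolute value, by $C|T|\log(4/|T|)$. There are $O(L^2)$ triangles, so $\sum_T|T|\log^2(4/|T|)\lesssim\ell^2$. Hence $|T_3|\lesssim\ell\|\psi\|$.

Insert the three bounds and (4.3) into (4.4). We get $\mathbb E\|\psi\|^2\lesssim\ell\,\mathbb E\Sigma+\ell^2$. Lemma 2 and (4.3) finish the proof. ∎

**Lemma 7.** *Suppose the walk on $\mathbb Z^2$ is almost surely transient. Then there is $c>0$ such that $\mathbb P(\mu(\text{hit }x)\ge c)\ge0.9$ for every rectangle and every interior site $x$.*

*Proof.* Identity (4.2) holds in any rectangle. Apply it to $F=\chi(\log\pi)/G$, where $\chi$ decreases smoothly from $1$ to $0$ on $[-T,0]$ and $|\chi'|\le2/T$. This gives
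$$\mathbb E\big[(1-\pi)\chi(\log\pi)/G\big]=-2\,\mathbb E\chi'(\log\pi)\le4/T.$$
The integrand on the left is nonnegative, and $G$ is bounded by the finite whole-plane Green function. So $\mathbb P(\pi\le e^{-T})\to0$ uniformly as $T\to\infty$. Finally, $\mu(\text{hit }x)=\pi/G$. ∎

## 5. From crossings to fluxes

We return to lattice coordinates. Let $p(r)$ be the averaged probability that the walk from $(0,1)$ leaves $(-r,r)\times(0,r)$ other than through the bottom. Put $N(r)=rp(r)$.

In a rectangle, the excursions from a given terminal that reach sup-distance $r$ have mean mass at most $\alpha p(r)$. So in a square of side $L$,
$$\mathbb E\Sigma\lesssim\sum_{r\le L\text{ dyadic}}(r/L)^{3/4}N(r).\tag{5.1}$$

Call $L$ *regular* if $N(r)\le(L/r)^{1/2}N(L)$ for all dyadic $r\le L$. Write $N=N(L)$. For regular $L$, Proposition 6 gives
$$\mathbb E\mathcal X\lesssim\ell N+\ell^2\qquad\text{in squares of side }L\text{ or }L/16.\tag{5.2}$$

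Put $r=L/16$ and define
$$Q=[-\tfrac L2,\tfrac L2]\times[0,L],\qquad Q'=[-\tfrac L4,\tfrac L4]\times[0,\tfrac L4].$$
On the bottom side take the intervals
$$I_-=[-r,-r/2],\qquad I_0=[-r/32,0],\qquad I_+=[r/32,r/16].$$
Call the other three sides of $Q$ *far*. Let $\mathcal C$ be the set of excursions in $Q$ from a far side to $I_0$. By (R), $\mathbb E\mu(\mathcal C)\gtrsim N$.

For $\gamma\in\mathcal C$, let $M_\gamma$ be the mass of excursions from $I_+$ that hit $\gamma$ before leaving the interior of $Q'$.

**Lemma 8.** *Let $L$ be regular, and let $\mathcal A\subset\mathcal C$ be deterministic with $\mathbb E\mu(\mathcal A)\gtrsim N$. If $\mathbb P(M_\gamma\ge q)\ge\frac1{10}$ for every $\gamma\in\mathcal A$, then $q\lesssim\ell+\ell^2/N$.*

*Proof.* The variables $M_\gamma$ and $\mu(\{\gamma\})$ depend on disjoint sets of rates. So the paths in $\mathcal A$ with $M_\gamma\ge q$ have mean mass at least $\mathbb E\mu(\mathcal A)/10$.

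Given the environment, choose $b^*\in I_0$ such that
$$\mu(\mathcal A,\ \text{end}>b^*)\le\mu(\mathcal A)/40\le\mu(\mathcal A,\ \text{end}\ge b^*).$$
Let $u(y)$ be the probability that the walk from $y$ exits $Q$ in $I_0$, at or to the left of $b^*$. Consider the paths of $\mathcal A$ that end there after visiting a site of $Q'$ with $u<\varepsilon$. By the Markov property, their mass is at most $\varepsilon\,\mu(\text{start far, hit }Q')$. Its mean is $O(\varepsilon N)$.

Let $\mathcal A'$ consist of the paths in $\mathcal A$ with $M_\gamma\ge q$ and with $u\ge\varepsilon$ at all their sites in $Q'$. For a small fixed $\varepsilon$, these estimates give $\mathbb E\mu(\mathcal A')\gtrsim N$.

If $\mathcal A'$ is nonempty, a mass of at least $\varepsilon q$ goes from $I_+$ to the part of $I_0$ at or to the left of $b^*$. The corresponding chords meet all chords from far sides that end in $I_0$ at or to the right of $b^*$. So the value of $\mathcal X$ in the reversed environment is at least $\varepsilon q\,\mu(\mathcal A')/40$. By (R) and (5.2), $qN\lesssim\ell N+\ell^2$. ∎

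**Lemma 9.** *If $\alpha\ge\alpha(\eta)$, then $N(L)\lesssim L^{2\eta}$ and $\mathbb E\Sigma\lesssim L^{2\eta}$ for all $L$.*

*Proof.* By (5.1), it suffices to bound $N$. If the bound fails, $N(L)/L^{2\eta}$ attains a record at arbitrarily large $L$. Such $L$ are regular and satisfy $N\ge L^{2\eta}$. By (2.3), any set of excursions with mean mass $\gtrsim N$ then has at least half its mean mass, with probability tending to one.

Classify the paths counted by $p(L)$ according to their exit from $(-r/8,r/8)\times(0,r)$. By symmetry, at least a third of their mass exits at the top, or at least a third exits on the right.

In the first case, use a square of side $r$. The mass from the middle quarter of its bottom to the middle half of its top has mean $\gtrsim N$. The same holds from left to right. Hence $\mathbb E\mathcal X\gtrsim N^2$, contradicting (5.2).

In the second case, consider the excursions from points $a\in I_0$ to far sides that leave $a+(-r/8,r/8)\times(0,r)$ on the right. Let $\mathcal A$ be the set of their reversals. Then $\mathbb E\mu(\mathcal A)\gtrsim N$.

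Fix such an excursion and a point $c\in I_+$. Stop the excursion on the vertical line through $c$. This initial part and its mirror image in that line form an arch over $c$. Every path from $c$ counted by $p(r)$ hits the arch. By symmetry, at least half of their mean mass hits the original part. Thus $\mathbb EM_\gamma\gtrsim N$ for all $\gamma\in\mathcal A$. Lemma 8 applies with $q\gtrsim N$ and gives $N\lesssim\ell$, again a contradiction. ∎

## 6. Regularity at most scales

Let $S$ be a dyadic square with lattice corners. Take the functions that are harmonic for the walk at its interior sites, and interpolate them bilinearly on unit cells. Let $\mathcal H(S)$ be the space of their gradients. In this section, $L^2(S)$ carries normalised Lebesgue measure.

Let $P_S^i$ be the orthogonal projection of the constant field $e_i$ onto $\mathcal H(S)$, and put $\kappa(S)=\sum_{i=1}^2\|P_S^i\|^2$. Then
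$$|\operatorname{avg}_SF|^2\le\kappa(S)\|F\|^2\qquad\text{for }F\in\mathcal H(S).\tag{6.1}$$

Divide $S$ into $4^j$ equal subsquares $S'$. Let $\widehat P_j^i$ be the field equal to $P_{S'}^i$ on each $S'$, and let $\bar\kappa_j$ be the average of the i.i.d. variables $\kappa(S')$. Since $\mathcal H(S)\subset\bigoplus\mathcal H(S')$,
$$\textstyle\sum_i\|\widehat P_j^i-P_S^i\|^2=\bar\kappa_j-\kappa(S)\ge0.\tag{6.2}$$

For $S$ of side $2^k$, put $b_k=(\mathbb E\kappa(S)^8)^{1/8}$. This sequence is nonincreasing. Call $k$ *$\delta$-flat* if $b_{k-j}\le2^{\delta j}b_k$ for all $0\le j\le k$.

Apply (6.1) to the first coordinate of $h$, with radial projection at the corners too. Its average gradient has size at least $1/L$. So, by (2.2),
$$\kappa(S)^{-1}\lesssim1+\textstyle\sum_e|\nabla_eh|^2\lesssim1+K^2\Sigma.$$
Lemmas 1 and 9 now give $b_k\gtrsim2^{-4\eta k}$. Working downwards from $n$, cover the non-flat indices by disjoint intervals $(k-j,k]$, on each of which $\log_2b$ drops by more than $\delta j$. We conclude that
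$$\text{the indices that are not }\delta\text{-flat have upper density at most }4\eta/\delta.\tag{6.3}$$

**Lemma 10.** *For each $\varepsilon>0$ there is $\delta>0$, independent of $\alpha$, with the following property. Let $k\ge1/\delta$ be $\delta$-flat, and let $S$ have side $2^k$. With probability at least $1-\varepsilon$, there is an $\mathbb R^2$-valued harmonic function $u$ in $S$ such that $|u(x)-x|\le\varepsilon2^k$ on the concentric square $\frac34S$.*

*Proof.* Consider any sequence with $\delta\to0$ and $k\to\infty$, allowing $\alpha$ to vary. Put $b=b_k$.

For fixed $j\ge1$, the variable $\kappa(S')/b$ has $L^8$ norm $1+o(1)$. By (6.2), the average of four independent copies has norm at least $1$. Uniform convexity of $L^8$ makes these copies asymptotically equal, so $\kappa(S')/b\to1$ in $L^8$. Since $0\le\kappa(S)\le\bar\kappa_1$ and $\kappa(S)/b$ has norm one, also $\kappa(S)/b\to1$.

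Let $F=2P_S^i/b=\nabla u^i$. Let $\mathsf E_j$ denote averaging over the subsquares of depth $j$. For $j\le k$, (6.1) gives
$$\mathbb E\|\mathsf E_jF\|^2\le4b^{-2}\,\mathbb E\big[\kappa(S)\max_{S'}\kappa(S')\big]\le4\cdot4^{j/8}2^{\delta j}\lesssim2^{j/2}.\tag{6.4}$$
The final bound also holds for $j>k$, because $\mathbb E\|F\|^2\le4/b\lesssim2^{\delta k}$.

For fixed $n$, (6.1) and (6.2) give
$$\|\mathsf E_n(F-2\widehat P_n^i/b)\|^2\le4b^{-2}\max_{S'}\kappa(S')\,\big(\bar\kappa_n-\kappa(S)\big)\longrightarrow0$$
in probability. The averages of $2P_{S'}^i/b$ over the subsquares are i.i.d. with bounded second moments. By the symmetries of the square, their mean is $b^{-1}\mathbb E\kappa(S')\,e_i\to e_i$. Taking $n$ much larger than $j$, we get $\mathsf E_jF\to e_i$ in probability for every fixed $j$.

Rescale $S$ to the unit square, and let $v$ be $u^i-x_i$ minus its mean. The standard Nečas and Haar estimates give
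$$\|v\|_{H^{2/3}}\lesssim\|\nabla v\|_{H^{-1/3}}\lesssim\sum_{j\ge0}2^{-j/3}\|\mathsf E_j\nabla v\|.$$
By (6.4), the right side tends to zero in probability.

The one-dimensional Sobolev inequality gives $\int\sup_{x_1}|v|^2\,dx_2\lesssim\|v\|_{H^{2/3}}^2$, and likewise in the other direction. So $v$ is uniformly small on some rectangular grid of lines, of any prescribed small mesh. The interpolated function $u^i$ obeys the maximum principle in each grid rectangle. The lemma follows. ∎

Put $R=10^{-5}L$. Call the environment *tame at scale $L$* if, for all $y\in[-L,L]^2$ and all sites $x\in B(y,2R)$,
$$P_x\big(\text{hit }B(y,R)\text{ before leaving }B(y,4R)\big)\ge c_0.$$
In a tame environment, the walk follows any prescribed curve in $[-L,L]^2$ of length $O(L)$, to within $5R$, with probability bounded below.

**Lemma 11.** *There are absolute constants $c_0,\delta>0$ such that, if $k$ is large and $k+2$ is $\delta$-flat, the environment is tame at scale $L=2^k$ with probability at least $0.9$.*

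*Proof.* Let $m$ be a large absolute constant, and put $\rho=L/m^6$. For a unit vector $e$, call a site $y$ *$e$-thin* if, with probability greater than $\frac12$, the walk from $y$ exits $B(y,\rho)$ at a point with $|(X-y)\cdot e|\le\rho/2$. No site is both $e$-thin and $e^\perp$-thin.

Let $\mathcal T(y,e)$ be the event that a lattice path of $e$-thin sites crosses lengthwise the $2\rho\times\rho$ rectangle centred at $y$ with long direction $e^\perp$. By planarity, $\mathcal T(y,e)$ and $\mathcal T(y,e^\perp)$ are disjoint. By rotation invariance, each has probability at most $\frac12$. These events are independent for centres at least $7\rho$ apart.

We claim that, with probability at least $0.95$, for all $x\in[-2L,2L]^2$ and all $e$,
$$P_x\big(|(X-x)\cdot e|>\rho/20\text{ at some time up to the exit from }B(x,m\rho)\big)\ge\tfrac14.\tag{6.5}$$

Suppose this fails at $(x,e)$. The conditional probability of the event in (6.5) is a martingale, and with positive probability it stays below $\frac12$. So there is a path in the strip from $x$ to the boundary of the ball along which it is below $\frac12$. Except within $\rho+1$ of that boundary, the sites of this path are $e'$-thin whenever $|e'-e|\le1/(100m)$.

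Round $x$ to a grid of mesh $\rho/100$, and $e$ to a net of size $O(m)$. The path then realises at least $\lfloor m/10\rfloor$ independent events $\mathcal T(y_i,e')$ along one of $O(m^{13})$ deterministic segments. The probability of this is $O(m^{13}2^{-m/10})$, which proves the claim.

By Lemma 10, with probability at least $0.95$ there is a harmonic $u$ within $\rho/1000$ of the identity on $[-\frac32L,\frac32L]^2$. Observe $u(X)$ at the successive times when the walk has moved distance $m\rho$. This gives a martingale $Y_n$ with steps at most $2m\rho$. By (6.5) and Doob's inequality, its conditional covariances are at least $c\rho^2$ times the identity.

Take $p=Cm^2$ with $C$ large. Taylor's formula shows that $|Y_n-y|^{-p}$ is a submartingale while $R/2\le|Y_n-y|\le3R$. Indeed, the second-order term is at least $cp^2\rho^2R^{-2}|Y_n-y|^{-p}$, and the remainder is smaller by a factor $O(pm^3\rho/R)=O(1/m)$. Optional stopping gives tameness. ∎

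## 7. Proof of the theorem

Take $\delta$ from Lemma 11 and put $\eta=\delta/40$. Let $\alpha_0\ge\alpha(\eta)$ be large enough for Section 4, and fix $\alpha\ge\alpha_0$. Recurrence is a translation-invariant event, so it has probability zero or one. Suppose the walk is almost surely transient.

**Choice of scales.** Lemma 7, applied at the centre of a square, gives $N(L)\ge c$. So the sequence $\log_2N(2^k)+k/2$ is at least $k/2-C$. Its increments are at most $3/2$, since $p$ is nonincreasing. Its record indices therefore have lower density at least $1/3$. These are the indices $k$ for which $2^k$ is regular. By (6.3), the set
$$\mathcal K=\{k:\ 2^k\text{ is regular and }k+2\text{ is }\delta\text{-flat}\}$$
has positive lower density. In particular $\sum_{k\in\mathcal K}1/k=\infty$.

Fix a large $k\in\mathcal K$ and put $L=2^k$. Translate the picture of Section 5 so that $Q'$ is centred at the origin. Let $\mu'$ be the excursion measure of $Q'$.

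**The flux is at most $Ck$.** Put $\mathsf F=\mu'(\text{start in }I_+,\text{ end in }I_-)$. By planarity, each such excursion meets every $\gamma\in\mathcal C$. Hence $M_\gamma\ge\mathsf F$.

If $\mathbb P(\mathsf F\ge q)\ge0.1$, Lemma 8 gives $q\lesssim\ell+\ell^2/N$. Regularity gives $\mathbb E\mathsf F\lesssim N$, so also $q\lesssim N$. Together these imply $q\lesssim\ell$. Thus
$$\mathbb P(\mathsf F\le Ck)\ge0.9.\tag{7.1}$$

**A constant flux reaches the origin.** By (R), the mass $\mu'(\text{start in }I_+,\text{ hit }0)$ has the same law as $\mu'(\text{hit }0)\,P_0(\text{exit }Q'\text{ in }I_+)$. Lemmas 7 and 11 give
$$\mathbb P\big(\mu'(\text{start in }I_+,\text{ hit }0)\ge c\big)\ge0.8.\tag{7.2}$$

**The return probability.** Let $B_k=B(0,L/16)$, with inner vertex boundary $\partial B_k$. Put
$$v(y)=P_y(\text{hit }0\text{ before }\partial Q'),\qquad q_k=\min_{\partial B_k}v.$$
Suppose the environment is tame. From every site of $\partial B_k$, the walk exits $Q'$ in $I_-$ with probability bounded below. Hence $\mu'(\text{start in }I_+,\text{ hit }B_k)\lesssim\mathsf F$.

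Also $\max_{\partial B_k}v\lesssim q_k$. Indeed, the maximum principle gives a path from a maximiser to $0$ along which $v$ is at least this maximum. From any site of $\partial B_k$, with probability bounded below, the walk makes a circuit around $0$ inside $B(0,L/32)$ before reaching $\partial Q'$. That circuit meets the path.

Consequently $\mu'(\text{start in }I_+,\text{ hit }0)\lesssim\mathsf F\,q_k$. Combining this with (7.1), (7.2) and Lemma 11, we obtain
$$\mathbb P(q_k\ge c/k)\ge\tfrac12\qquad\text{for all large }k\in\mathcal K.$$

**Conclusion.** Let $H_n$ be the sum of $1/k$ over these indices up to $n$. The corresponding sum of $k^{-1}\mathbf 1\{q_k\ge c/k\}$ is at most $H_n$ and has mean at least $H_n/2$. It is therefore at least $H_n/4$ with probability at least $1/3$. Since $H_n\to\infty$, we have $\sum_kq_k=\infty$ with probability at least $1/3$.

Start the walk at the origin. After its first visit to $\partial B_k$, it returns to the origin before reaching $\partial Q'$ with probability at least $q_k$. These time windows are disjoint for indices differing by at least three, because $Q'$ lies well inside $B_{k+3}$. The quenched expected number of returns is thus at least $\frac13\sum_kq_k$. It is infinite with positive probability, contradicting almost sure transience. ∎
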